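\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\Cay}{\operatorname{Cay}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title{Hamilton decompositions of abelian Cayley graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alspach conjectured in 1984 that every connected Cayley graph of even degree on a finite abelian group can be decomposed into Hamilton cycles. We prove this conjecture for all degrees above an absolute constant, with no assumption on the group, its order or the generating set. For odd degree we obtain Hamilton cycles and one perfect matching. The proof uses permanent estimates to split the graph into $2$-factors with few cycles, and then joins the cycles of all these factors simultaneously.
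\end{abstract}

\section{Introduction}

A \emph{Hamilton decomposition} of a regular graph is a partition of its edges into Hamilton cycles and, if the degree is odd, one perfect matching. The oldest result about such decompositions is Walecki's construction for complete graphs (see \cite{ABS}). K\"uhn and Osthus \cite{KO} extended it to all large regular robust expanders of linear degree. Much less is known about graphs which are sparse and expand poorly. Cayley graphs on abelian groups form a basic class of this kind. They are Hamiltonian whenever they are connected and have at least three vertices (see \cite{CQ}), and in 1984 Alspach \cite{Als} proposed the following strengthening.

\begin{conjecture}\label{conj}
Every connected Cayley graph of even degree on a finite abelian group has a Hamilton decomposition.
\end{conjecture}

Bermond, Favaron and Mah\'eo \cite{BFM} proved the conjecture for degree four, and the corresponding statement for degree five follows (see \cite{BHP}). For degree six there are partial results, for example by Dean \cite{Dean} and Westlund \cite{West}. The known results for larger degrees need a special generating set. Liu proved the conjecture for minimal generating sets in groups of odd order \cite{Liu1}, and under a stronger minimality condition in groups of even order \cite{Liu2}. It is also known for products of cycles (see \cite{ABS,Stong}) and for Paley graphs \cite{ABD}. Versions for infinite groups were obtained in \cite{ELP,EL}. The recent advances on Hamilton cycles in arbitrary Cayley graphs \cite{BDMP,BJ} require the degree to grow with the order. Commutativity cannot be dropped, as Bryant and Dean \cite{BD} constructed connected Cayley graphs without Hamilton decompositions.

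In this paper we prove Conjecture \ref{conj} for all but finitely many degrees.

\begin{theorem}\label{main}
There is an absolute constant $d_0$ such that every connected Cayley graph of degree $d\ge d_0$ on a finite abelian group has a Hamilton decomposition.
\end{theorem}

The order of the group can be anything larger than $d$. In particular, the theorem covers all connected circulants, and all connected Cayley graphs on $\mathbb Z_2^k$ or $\mathbb Z_3^k$, of large degree. Our argument says nothing about degrees below $d_0$.

We build on the method of Ferber, Krivelevich and Sudakov \cite{FKS}, which has its roots in \cite{Alon,FK}. They use permanent estimates to find edge-disjoint $2$-factors with few cycles in a dense graph, and convert these into Hamilton cycles with the help of a reserved subgraph. An abelian Cayley graph comes with a $2$-factorization, but generators of small order give factors with linearly many cycles. We apply the permanent argument inside cosets of bounded subgroups to make almost all cycles long. We then join cycles by exchanging colors on $4$-cycles, a standard operation in this area \cite{BFM,Stong,Liu1,ELP}.

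In a decomposition no edges can be set aside, so an exchange which joins two cycles of one factor may split a cycle of another. Our substitute for the reserved subgraph is a supply of short cycles, called beads. A bead makes an exchange harmless, and an unused bead can be removed at no cost, in the spirit of the absorbing method \cite{RRS}. All exchanges are selected at once by a theorem of Aharoni and Berger \cite{AB}. This works unless the graph consists of dense cosets with few edges between them, a case which we treat separately in Section \ref{sec:bottle}.

\medskip\noindent{\bf Definitions and notation:}
Throughout, $\Gamma$ is a finite abelian group of order $n$, the set $S=-S\subseteq\Gamma\setminus\{0\}$ generates $\Gamma$, and $G=\Cay(\Gamma,S)$ has degree $d=|S|$. We write $(x,s)$ for the edge $\{x,x+s\}$ and say that it has \emph{direction} $s$.

A \emph{color} is a pair $c=\{c^+,c^-\}$ of distinct elements of $S$ which are either inverse to each other or both involutions. The edges with direction in $c$ form a $2$-factor. Its cycles, the \emph{$c$-lines}, are the cosets of $\gen c$ and have length $m(c)\ge3$. If $d$ is even, we fix a partition of $S$ into colors, which gives the \emph{natural coloring} of the edges. In every coloring we consider, each color class is a $2$-factor, and a \emph{$c$-cycle} is a cycle of color $c$. An edge is \emph{natural} if it has its natural color.

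A \emph{square} is a $4$-cycle $x,\,x+s,\,x+s+s',\,x+s'$ with $s,s'\in S$. If two colors alternate on it, we \emph{switch} it by exchanging these colors. If its two edges of color $c$ lie on different $c$-cycles, the switch merges these cycles. We write $a\ll b$ to mean that $a$ is sufficiently small in terms of $b$, and we always assume that $d$ is large.

\section{Tools}

\subsection{Probabilistic tools}

\begin{lemma}\label{conc}
Let $M$ be a constant. Consider a family of sums, each with at most $Md$ terms, where every term takes values in $[0,M]$ and is a function of some variables from an independent family. Suppose that:
\begin{enumerate}[(i)]
\item every term shares variables with at most $M$ other terms of its sum, and
\item every sum shares variables with at most $d^M$ other sums.
\end{enumerate}
Then with positive probability every sum is within $d^{2/3}$ of its mean.
\end{lemma}

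\begin{proof}
Split a sum into $M+1$ sums of independent terms. By Hoeffding's inequality, it deviates by more than $d^{2/3}$ with probability $\exp(-\Omega(d^{1/3}))$. Now apply the Local Lemma \cite{AS}.
\end{proof}

We will also use the theorem of Pippenger and Spencer \cite{PS}, in the form given by Kahn \cite{Kahn}.

\begin{theorem}\label{kahn}
For every $\eta>0$ there is $\delta>0$ such that the following holds. If a hypergraph has edges of size at most three, degrees at most $\Delta$ and codegrees at most $\delta\Delta$, then its edges can be partitioned into at most $(1+\eta)\Delta$ matchings.
\end{theorem}

\subsection{Independent bases}

Aharoni and Berger \cite{AB} proved the following. If a matroid and a graph of maximum degree at most $\Delta$ have the same ground set, and the matroid has $2\Delta$ disjoint bases, then some base is independent in the graph. We need a weighted form.

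\begin{lemma}\label{base}
Let a matroid with rank function $\operatorname{rk}$ and a graph $F$ have the same ground set $V$, whose elements carry nonnegative weights. Suppose that:
\begin{enumerate}[(i)]
\item every $U\subseteq V$ has weight at least $\operatorname{rk}(V)-\operatorname{rk}(V\setminus U)$, and
\item every neighborhood in $F$ has weight less than $1/2$.
\end{enumerate}
Then some base is independent in $F$.
\end{lemma}

\begin{proof}
Increasing the weights slightly, assume that they are positive multiples of $1/N$ for an even integer $N$. Replace an element of weight $i/N$ by $i$ parallel copies, and join copies of adjacent elements. The new graph has maximum degree at most $N/2$. By (i) and Edmonds' base packing theorem \cite{Edm}, the new matroid has $N$ disjoint bases.
\end{proof}

\subsection{Permanent estimates}

The next lemma is a version of the main lemma of \cite{FKS} in which the degree may be bounded. A sharper bound for a related problem appears in \cite{CDG}.

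\begin{lemma}\label{perm}
Let $B$ be a $k$-regular bipartite graph with parts of size $N$, where $k\ge3$, and let $\pi$ be any bijection between its parts. Then $B$ has a perfect matching which forms at most $2N/\ln k$ cycles with $\pi$.
\end{lemma}

\begin{proof}
Identify the parts along $\pi$, so that perfect matchings become permutations. By the Van der Waerden bound \cite{Ego,Fal}, there are at least $N!(k/N)^N\ge(k/e)^N$ of them. List the cycles of a permutation in the order of their least elements, starting each cycle at its least element. The permutation is determined by the set of last elements of its cycles and the images of the other elements. Thus at most $\binom Ni k^{N-i}$ of our permutations have $i$ cycles. The sum over $i>2N/\ln k$ is at most $2^Nk^Ne^{-2N}<(k/e)^N$.
\end{proof}

\subsection{Sparse cuts}

Let $Z\subseteq\Gamma$, let $A\subseteq S$, and let $\Lambda$ be a subgraph of $G[Z]$. Given $\kappa>0$, call $b\in S$ \emph{common} if for every $x\in\Gamma$ at least $\kappa d$ elements $a\in A$ satisfy $(x+a,b)\in\Lambda$. A function $\varphi:Z\to\{0,1\}$ \emph{cuts} an edge if it takes different values at its ends. The following lemma says that a sparse cut is close to a periodic one.

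\begin{lemma}\label{cuts}
Suppose that:
\begin{enumerate}[(i)]
\item $|Z\cap(x+A)|\ge\kappa d$ for every $x\in\Gamma$;
\item for every $x\in\Gamma$ and $w\in A$, all but at most $1/\kappa$ elements $w'\in A$ have the following property: if $x+w,x+w'\in Z$, then for at least $\kappa d$ elements $a\in A$ the walk
\[x+w,\quad x+w+a,\quad x+w+w'+a,\quad x+w'+a,\quad x+w'\]
lies in $\Lambda$;
\item $\varphi$ cuts at most $2d/\kappa$ edges of $\Lambda$.
\end{enumerate}
Then there is $\psi:\Gamma\to\{0,1\}$ such that:
\begin{enumerate}[(a)]
\item for every $x$, we have $\varphi=\psi(x)$ at all but $O(\kappa^{-2})$ points of $Z\cap(x+A)$, and
\item $\psi$ is invariant under translation by every common $b$ which is the direction of fewer than $\kappa d/4$ cut edges.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $x$. Call $w\in A$ bad if at least $\kappa d/8$ cut edges contain $x+w$, or at least $\kappa d/8$ cut edges have direction $w$. There are $O(\kappa^{-2})$ bad elements. Choose a good $w$ with $x+w\in Z$, and put $\psi(x)=\varphi(x+w)$. If $w'$ is good and has the property in (ii), then fewer than $\kappa d$ of the walks contain a cut edge, so $\varphi(x+w')=\psi(x)$. This gives (a).

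For $b$ as in (b), at least $\kappa d/2$ elements $a\in A$ give an uncut edge $(x+a,b)\in\Lambda$. By (a), for one of them $\psi(x)=\varphi(x+a)=\varphi(x+b+a)=\psi(x+b)$.
\end{proof}

\subsection{$2$-factorizations with few cycles}\label{sec:few}

From here to the end of Section \ref{sec:nobottle}, the degree $d$ is even and we use constants
\[\frac1d\ll\xi\ll\kappa\ll\frac1R\ll\frac1J\ll\frac1j\ll\frac1k\ll\beta\ll\frac1K\ll\lambda\ll\eps\ll1,\]
as well as $L=20K$ and $\ell=L^j+100L$. The constants in $O(\cdot)$ and $\Omega(\cdot)$ are absolute. Those in $O_R(\cdot)$ and $\Omega_R(\cdot)$ may depend on $R$ and on the constants to its right.

Call a color $c$ \emph{short} if $m(c)<L$. Its \emph{type} is $(\mathbb Z_2^2;(1,0),(0,1))$ if it consists of involutions, and $(\mathbb Z_{m(c)};1,-1)$ otherwise. A \emph{pack} is a set $Q$ of $j$ short colors of one type $(\Theta;\theta^+,\theta^-)$, together with a homomorphism $\chi:\gen Q\to\Theta$ such that $\chi(c^\pm)=\theta^\pm$ for all $c\in Q$.

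Any $Lj$ short colors of one type contain a pack. Indeed, a random homomorphism from the group they generate to $\Theta$ suits each of them with probability $1/m(c)$ or $1/16$. Hence all but at most $L^2j$ short colors can be partitioned into packs. We call the other short colors \emph{strays}. Partition all colors into \emph{teams} of size between $J$ and $3J$, so that each pack lies in one team and each team contains at most one stray.

The edges of different teams are recolored independently, so fix a team $T$. The \emph{$T$-distance} is the distance in the graph formed by its edges, and $B(x,i)$ denotes a ball in this metric. Since $|B(0,i)|\le(2i+1)^{6J}$, there is $i_0$ with $\ell<i_0\le R/10$ and
\[|B(0,i_0-\ell)|\ge(1-\beta)|B(0,i_0+\ell)|.\]
We use a random partition of a familiar kind (cf.\ \cite{CKR}). Give the vertices independent uniform labels from $[0,1]$, and let the \emph{center} of $x$ be the vertex of least label in $B(x,i_0)$. The vertices with a given center form a \emph{cell}. A vertex $x$ is \emph{deep} if $B(x,\ell)$ lies in one cell. This has probability at least $1-\beta$, since it holds whenever the least label in $B(x,i_0+\ell)$ lies in $B(x,i_0-\ell)$.

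Each cell is now treated independently, using random variables attached to its center, and only edges inside it are recolored. Choose at random an ordered pair of \emph{idle} colors of $T$, and $k$ other colors of $T$ called \emph{donors}. The remaining colors are \emph{active}. Then do the following.

\smallskip
\emph{Packs.} Consider a pack $Q$ and a coset of $\gen Q$ contained in the cell. The cosets of $\ker\chi$ inside it are arranged in a cycle, and every line of a color in $Q$ goes once around this cycle. Choose a random pair of consecutive cosets, and call the edges of $Q$ between them the \emph{layer}. Its edges of active colors form a regular bipartite graph of degree at least $j/2$. Uncolor them. What remains of each active color is a system of paths pairing the two sides. Take the active colors in random order, and give each a perfect matching of the uncolored edges, chosen uniformly among those which create the fewest cycles.

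\smallskip
\emph{The stray.} Suppose that $T$ contains an active stray $t$. The elements $b^-$ of the donors $b$ generate a subgroup of $\Gamma/\gen t$ of order at least $k/L$. In each coset of this subgroup choose a uniformly random Hamilton path of the corresponding Cayley graph. The vertices of these paths are $t$-lines. Delete the lines not contained in the cell, and delete each edge of the paths with probability $\beta$.

Let $\Pi_0,\dots,\Pi_p$ be a remaining path, in a random one of its two orientations. Write $\Pi_i=\Pi_{i-1}+b_i$, where $b_i=\pm b^-$ for a donor $b$, chosen at random if there are several possibilities. Choose a random directed edge $e_1$ of $\Pi_0$, and let $e_{i+1}$ be the edge following $e_i+b_i$ on $\Pi_i$. Switch the squares with opposite edges $e_i$ and $e_i+b_i$, for $1\le i\le p$. This merges $\Pi_0,\dots,\Pi_p$ into one cycle.

\smallskip
\emph{The ring.} If the center $y$ is a deep vertex of the cell, then with probability $1/2$ do the following. Choose random elements $b$ and $f$ of the first and second idle color. If the line through $(y,b)$ is a triangle, call it a \emph{ring}. Otherwise let $P$ be the path of three edges in this line with middle edge $(y,b)$. If $P$ and $P+f$ are disjoint, switch the two squares formed by an end edge of $P$ and its translate by $f$. This creates the monochromatic cycle $y,y+b,y+b+f,y+f$, which we also call a \emph{ring}. In both cases $(y,b)$ is the \emph{handle} of the ring.

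\smallskip
We call the result the \emph{base coloring}. Its distribution is translation invariant.

\begin{lemma}\label{basecol}
The base coloring has the following properties, for every color $c\in T$.
\begin{enumerate}[(i)]
\item Every $c$-cycle has a natural edge. On a $c$-cycle of length more than $16$, any five consecutive edges include a natural edge of direction $c^+$.
\item Each edge is natural with probability at least $0.3$, and each vertex lies on a $c$-cycle shorter than $L$ with probability $O(L\beta)$.
\item Let $Y$ consist of two edges on different $c$-lines, or of a path of at most three edges in a $c$-line. Condition on the cells, the idle colors and the donors. Suppose that each component of $Y$ has a deep vertex in whose cell $c$ is active. Then with probability at least $\beta^3$ all edges of $Y$ are natural and lie on cycles of length at least $L$.
\end{enumerate}
\end{lemma}

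\begin{proof}
(i) In a pack, natural paths of $m(c)-1$ edges alternate with single edges. For a stray, natural paths of at least $m(c)-2$ edges alternate with paths of at most two other edges. A donor receives only edges of $t$-lines, at most two from each line, and if it consists of involutions then it keeps all edges of direction $c^+$. An idle color loses only a matching in the cell, and if it consists of involutions then its altered cycles have length at most $16$. Edges between cells stay natural, and (i) follows.

(ii) With probability $1-O(\beta)$ a given vertex $x$ is deep and $c$ is active in its cell. Assume this. If $c$ is not short, its line is unchanged within $B(x,\ell)$. If $c$ is a stray, an edge at $x$ stays natural with probability at least $1/3$. Moreover, the path containing its line has at least $L$ lines with probability $1-O(L\beta)$.

If $c$ is in a pack, an edge avoids the layer with probability at least $2/3$. Fix the layer, and let its sides have size $N$. With probability $1-O(j^{-1/2})$ the uncolored graph has degree at least $\sqrt j$ when $c$ is treated. Lemma \ref{perm} then gives at most $4N/\ln j$ cycles of color $c$ in the coset. The group $\ker\chi$ acts transitively on the $N$ paths of this color. Hence, given the layer, $x$ lies on a cycle shorter than $L$ with probability at most $\beta$.

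(iii) This is clear if $c$ is not short. In a pack, the layers avoid $Y$ with probability at least $L^{-2}$, and we apply the last estimate. For a stray, with probability at least $1/2$ the lines of $Y$ are more than $L$ steps from the ends of their Hamilton paths. Then, with probability at least $\beta^2(1-\beta)^{2L}$, they become ends of distinct paths with at least $L$ lines each. Such an end line loses just one edge, which is uniformly distributed. So $Y$ stays natural with a further probability of at least $L^{-2}$.
\end{proof}

In (iii), as everywhere, a path has distinct vertices, so it has fewer than $m(c)$ edges.

\subsection{Beads}

To \emph{paint} a path or an even cycle $e_1,e_2,\dots$ with a color $u$, we switch the squares with opposite edges $e_i,\,e_i+u^+$ for odd $i$, and $e_i,\,e_i+u^-$ for even $i$. If all edges of these squares are distinct and natural, then every $e_i$ receives color $u$.

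A \emph{gadget} is specified by a vertex $x$ and six distinct colors of $T$. Let $b,f,a,g$ be the elements $c^+$ of the first four, and let $u,v$ be the last two. To \emph{install} the gadget, we paint with $u$ the edge $(x+a,f)$ and the cycle
\[x,\quad x+b,\quad x+b+f,\quad x+f,\]
and we paint with $v$ the path
\[x+a,\quad x,\quad x+g,\quad x+g+a,\quad x+g+a+f,\quad x+a+f,\quad x+f.\]
The painted cycle is a \emph{bead} of color $u$, with \emph{base} $x$ and \emph{handle} $(x,b)$. The square $x,x+a,x+a+f,x+f$ is its \emph{latch}. Switching the latch joins the bead to the $u$-cycle through $(x+a,f)$. At the same time, it replaces the path of color $v$ by another path with the same ends and the same vertices. So it leaves the vertex sets of the $v$-cycles unchanged.

We group the edges of the eleven squares used in the installation into $35$ \emph{sites}. The one or two edges of natural color $u$ used at a vertex painted with $u$ form a site, and likewise for $v$. Each other edge is a site by itself. Every site contains a vertex which is written above as $x$ plus a sum of generators, possibly shifted by $u^\pm$ or $v^\pm$. By inspection, for any two sites of the same natural color there is another of the six colors which contributes exactly one generator to one of these two vertices and nothing to the other. Hence:
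\begin{quote}
$(*)$ If only that color varies, one of the two vertices stays fixed and the other takes distinct values.
\end{quote}

\emph{Propose} each gadget independently with probability $\eps/J^5$. A proposal is \emph{valid} if:
\begin{itemize}
\item $x$ is deep, and the six colors are active and are not strays;
\item in the base coloring its sites are natural and lie on cycles of length more than $40$; and
\item any two of its sites are more than $20$ steps apart along the monochromatic cycles.
\end{itemize}
Install every valid proposal none of whose sites is within $20$ such steps of a site of another valid proposal.

In the resulting coloring, call a $c$-cycle \emph{rich} if it has at least $K$ natural edges of direction $c^+$. A natural edge on a rich cycle is \emph{free}. On every cycle which is neither rich nor a bead, choose a random natural edge and call it a \emph{root}. This is possible by part (i) of the next lemma. Let $p_{b,u}$ be the probability that a given vertex is the base of a bead of color $u$ whose gadget has first generator $b$, and put $p_b=\sum_up_{b,u}$.

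\begin{lemma}\label{beads}
\begin{enumerate}[(i)]
\item Every cycle other than a bead has a natural edge, and every cycle of length at least $L$ is rich.
\item Each edge is free with probability at least $1/4$ and is a root with probability at most $\lambda$.
\item We have $p_{b,u}=O(\eps/J)$ for all $b,u$, and $p_b=\Omega(\eps)$ for $\Omega(J)$ of the generators $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) An altered cycle other than a bead consists of segments of base cycles, each with at least $20$ edges, joined by paths of at most six new edges. So the claim follows from Lemma \ref{basecol}(i).

(ii) An edge lies in $O(J^5)$ gadgets, so it is recolored with probability $O(\eps)$. It remains to count the $c$-cycles shorter than $L$, beads excluded. By Lemma \ref{basecol}(ii), their expected number in the base coloring is $O(L\beta n)$.

Give the gadgets independent random times, and install them in this order. Suppose that the sites of color $c$ of a gadget are pairwise more than $L$ steps apart along the current $c$-cycles. Then every new short cycle other than the bead contains all but one site of an old cycle, and is at least as long as that cycle. So our count does not grow. In any case it grows by $O(1)$.

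If a gadget is installed, withdrawing its proposal changes no other decision. Conditioning on a given gadget not being proposed at most doubles probabilities. We may therefore estimate the chance that two of its sites are close by using the unconditioned coloring at an independent random time. By $(*)$ this chance is $O(L/J)$, on average over the gadgets using $c$. Thus the expected increase is $O(Ln/J)$. By translation invariance, a vertex lies on a short cycle other than a bead with probability $O(L^2\beta+L^2/J)\le\lambda$. Together with (i) and Lemma \ref{basecol}(ii), this gives (ii).

(iii) The upper bound is immediate from the proposal probability. For the lower bound, choose the six colors uniformly. By $(*)$, with probability $1-O(L^j/J)$ none is a stray, no two lie in one pack, and no two sites with a color in a pack $Q$ lie in the same coset of $\gen Q$. If moreover $x$ is deep and the colors are active, then the sites avoid the layers independently, each with probability at least $1/3$.

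The other requirements for validity fail with probability $O(L\beta+1/J)$, by Lemma \ref{basecol}(ii) and $(*)$. Another proposal interferes with probability $O(\eps)$. So a proposal is installed with average probability at least $3^{-36}$. Hence $\sum_bp_b=\Omega(\eps J)$, while each $p_b$ is $O(\eps)$.
\end{proof}

By the \emph{state} of $T$ at $x$ we mean the colors of the edges of $T$ within $T$-distance two of $x$, together with the information about which of them are free, are roots, are handles or lie on rings. By Lemma \ref{beads}(i), it is determined by random variables attached to vertices of $B(x,R/2)$. Call $y\in\Gamma$ \emph{near} for $T$ if $y\in B(0,R)$. There are $O_R(1)$ such elements, and the states at $x$ and $x'$ are independent unless $x-x'$ is near.

\section{Decomposing Cayley graphs without bottlenecks}\label{sec:nobottle}

A \emph{$C$-bottleneck} of $G$ is a proper subgroup $H$ of $\Gamma$ with $|H|\le Cd$ and $|S\setminus H|\le C$. Put $C=16/\kappa^2$. With $D=\emptyset$, the following proposition proves Theorem \ref{main} for graphs of even degree without a $C$-bottleneck. The set $D$ will be needed in Section \ref{sec:bottle}.

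\begin{proposition}\label{robust}
Let $G$ have large even degree and no $C$-bottleneck, and fix its colors and teams. Let $D\subseteq E(G)$, and suppose that:
\begin{enumerate}[(i)]
\item the edges of $D$ of each natural color $c$ form a matching $D_c$;
\item $D$ has at most $\xi d$ edges of each direction;
\item for every vertex $x$ there are at most $\xi d$ teams $T$ for which an edge of $D$ belonging to $T$ has an end within $T$-distance $R$ of $x$.
\end{enumerate}
For each $c$ let $F_c$ be an arbitrary perfect matching, made of new edges, on the vertices covered by $D_c$. Then $G-D$ can be colored so that each color $c$ forms a Hamilton cycle together with $F_c$.
\end{proposition}

\noindent{\bf Proof.} Ignore $D$ for now, and perform the random construction of Section 2 for all teams. Let $T_b$ denote the team of a generator or color $b$.

\medskip\noindent\emph{Links.}
By Lemma \ref{beads}(iii), there is a set $A_0$ of $\Omega(d)$ generators with $p_b=\Omega(\eps)$. Say that $b\in A_0$ is \emph{unsuitable} for a color $c$ if $c^+$ or $c^-$ is near for $T_b$. Call $c$ \emph{exceptional} if at least half of $A_0$ is unsuitable for it. By double counting, there are $O_R(1)$ exceptional colors.

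Obtain $A_c$ from $A_0$ by deleting the generators which are near for $T_c$ or belong to exceptional colors. If $c$ is not exceptional, delete the unsuitable generators as well. Then $|A_c|=\Omega(d)$, and $A_c$ contains no generator of $T_c$.

Let $s\in c$ and $b\in S\setminus c$. We define when a triple $(x,s,b)$ is \emph{ready}.
\begin{itemize}
\item If $c$ is not exceptional and $b\in A_c$, the triple is of \emph{bead type}. It is ready if $x$ and $x+s$ are bases of beads of the same color, with handles $(x,b)$ and $(x+s,b)$.
\item Otherwise it is of \emph{ring type}. It is ready if $(x,b)$ is the handle of a ring, $(x+s,b)$ is natural and lies on no ring, and neither edge is a root.
\end{itemize}
For $b\in A_c$ put $\omega(s,b)=1/(|A_c|\Pr[(x,s,b)\text{ is ready}])$. For the bead type, this probability is
\begin{equation}\label{beadprob}
\sum_up_{b,u}^2\ge p_b^2/(3J)=\Omega(\eps^2/J).
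\end{equation}

A \emph{link} of color $c$ is a ready triple $(x,s,b)$ with $s\in c$, of one of the following two kinds. Its square is $x,x+s,x+s+b,x+b$.
\begin{itemize}
\item In an \emph{ordinary link}, $s=c^+$, the edges $(x,s)$ and $(x+b,s)$ are free, and $b\in A_c$ or $b\notin\gen c$. Its weight is $\lambda\omega(s,b)$ if $b\in A_c$, and $\kappa/d$ otherwise.
\item In a \emph{root link}, $(x,s)$ is a root, $b\in A_c$, and $(x+b,s)$ is free. Its weight is $5\omega(s,b)$. Here we fix one representation $(x,s)$ of each root.
\end{itemize}
Let $Z_c$ be the set of $x$ for which $(x,c^+)$ is free. Let $\Lambda_c$ be the graph on $Z_c$ consisting of the edges $(x,b)$ given by the ordinary links $(x,c^+,b)$, and of the edges of color $c$ with direction in $c$.

We check that the relevant events have probability $\Omega_R(1)$. Consider first a triple $(x,s,b)$ of ring type. With probability $\Omega_R(1)$, the vertex $x$ has the least label in $B(x,i_0+\ell+1)$, and its cell makes a ring with generators $b$ and $f$. Here we choose $f\notin c$ so that $P+f$ is disjoint from $P$ and does not contain the edge $(x+s,b)$, which excludes $O(1)$ values. If $(x+s,b)$ lies inside another cell, we also ask that the color of $b$ be idle there and that no ring be made there.

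Then $(x+s,b)$ is natural and lies on no ring. Its cycle has at least two natural edges: either this cycle leaves a cell, or it stays in a cell where its color has lost only a matching. The ring also has two natural edges. So with probability at least $1/4$ neither of our two edges is a root, and the triple is ready.

Next let $b\notin\gen c$. By Lemma \ref{basecol}(iii), and because with probability $\Omega_R(1)$ no gadget is proposed in the cells concerned, $x,x+b\in Z_c$ with probability $\Omega_R(1)$. If $T_b\ne T_c$, this is independent of readiness. If $T_b=T_c$, we apply Lemma \ref{basecol}(iii) after the conditioning above, asking also that $c$ be active. For $b\in c$ we apply it instead to the path formed by $(x,c^+)$, $(x,b)$ and $(x+b,c^+)$. Thus
\begin{equation}\label{linkprob}
\Pr[(x,b)\in\Lambda_c]=\Omega_R(1)\qquad\text{for all }b\in c\cup(S\setminus\gen c).
\end{equation}

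\medskip\noindent\emph{Counting links.}
We claim that some outcome satisfies the following for all $c$, all $s\in c$ and all $x$.
\begin{enumerate}[(P1)]
\item The sum of $\omega(s,b)$ over all $b\in A_c$ with $(x,s,b)$ ready and $(x+b,s)$ free is at least $0.24$.
\item Conditions (i) and (ii) of Lemma \ref{cuts} hold for $Z_c,A_c,\Lambda_c$, and every $b\in c\cup(S\setminus\gen c)$ is common.
\item For every edge which is not a root, the links whose squares contain it have total weight at most $1/10$.
\end{enumerate}
We first compute the means. The sum in (P1) has mean at least $1/4$, by Lemma \ref{beads}(ii) and the independence of different teams. Condition (i) in (P2) follows from Lemma \ref{beads}(ii), and commonness follows from \eqref{linkprob}.

For condition (ii), fix $x$ and $w$. We count the $a$ for which the three inner vertices of the walk lie in $Z_c$ and the four triples along it are ready. These seven events are independent provided that $a,w,w'$ belong to different teams, $w-w'$ is not near for $T_c$, and none of $w-w'$ and $w-w'\pm c^+$ is near for $T_a$. By double counting, for all but $O_R(1)$ elements $w'$ this holds for a third of the $a\in A_c$. The mean is then $\Omega_R(d)$.

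For (P3), note that an edge lies in $O(d)$ squares. So the links of weight $\kappa/d$ contribute $O(\kappa)$. An edge serving as $(x,b)$ or $(x+s,b)$ lies in $O_R(1)$ links of exceptional colors, and these contribute $O_R(1/d)$. Two cases remain.
\begin{itemize}
\item For a free edge $(y,s)$, the contribution is bounded by $O(1)$ sums of the form
\[\sum_{b\in A_c}\omega(s,b)\,{\bf1}[(x,s,b)\text{ is ready}]\,\bigl(\lambda+5\cdot{\bf1}[(x,s)\text{ is a root}]\bigr),\]
with $x=y-b$. There are also $O(1)$ such sums with $x=y$ and without the root term. Each has mean $O(\lambda)$.
\item For the handle $(y,b)$ of a bead of color $u$ with base $y$, it is bounded by two sums, one for each sign, of the form
\[\sum_s\omega(s,b)\,{\bf1}[y\pm s\text{ is the base of such a bead}]\,\bigl(\lambda+5\cdot{\bf1}[(y,\pm s)\text{ is a root}]\bigr).\]
Here $s$ runs over the generators for which $(y,s,b)$ is of bead type. By \eqref{beadprob} and Lemma \ref{beads}, the mean is $O(\lambda/\eps)$. We consider these sums for all $y,b,u$.
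\end{itemize}

In all these sums, each term depends on $O(1)$ states. Each state is of one of two forms. Either its team is fixed and its vertex moves injectively with the index of summation, or its team is that of the index and its vertex is fixed, up to one step in that team. Hence each term shares variables with $O_R(1)$ others. After multiplying the weighted sums by $d$, we can apply Lemma \ref{conc}. It gives (P1)--(P3) with room to spare.

\medskip\noindent\emph{Inserting $D$.}
Whenever a cell of a team contains an end of an edge of $D$ belonging to this team, \emph{reset} it to the natural coloring. Now $D$ is natural. Delete it and add the matchings $F_c$. Define rich cycles and free edges as before.

Cycles which avoid the reset cells are unchanged and keep their roots. Every other cycle has a natural edge at a vertex of a reset cell, by (i). If it is not rich, we take such an edge as its root. We then define the links as before, with the same weights.

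Only states within $T$-distance $R$ of an edge of $D$ belonging to $T$ have changed. By (ii) and (iii), this affects $O_R(\xi d)$ terms of each sum above. As $\xi\ll\kappa$, properties (P1)--(P3) still hold.

\medskip\noindent\emph{Selecting links.}
Fix $c$, and regard the ordinary links as edges of a multigraph whose vertices are the rich $c$-cycles. We claim that every cut of this multigraph has weight at least $2$.

Suppose not, and let $\varphi:Z_c\to\{0,1\}$ record the side of each point in a cut of smaller weight. Every ordinary link has weight at least $\kappa/d$, and edges of color $c$ are not cut. So $\varphi$ cuts at most $2d/\kappa$ edges of $\Lambda_c$. Take $\psi$ from Lemma \ref{cuts}.

If $x\in Z_c$ and $\varphi(x)\ne\psi(x)$, then by (P1) and part (a) of that lemma, the links $(x,c^+,b)$ in the cut have weight at least $\lambda/5$. Thus there are fewer than $10/\lambda<K$ such points. Each rich cycle has at least $K$ points in $Z_c$, so $\psi$ is not constant.

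The group $H$ of translations preserving $\psi$ is therefore proper. By part (b), it contains $\gen c$ and all but at most $16/\kappa^2$ generators. Choose $b\in S\setminus H$ and $x$ with $\psi(x)\ne\psi(x+b)$. Then $\psi(y)\ne\psi(y+b)$ for all $y\in x+H$. Since $b$ is common, averaging over this coset gives at least $\kappa|H|/2$ points $y$ in it with $(y,b)\in\Lambda_c$. For all but $2K$ of them this edge is cut. Hence $\kappa|H|/2-2K\le4d/\kappa$, so $H$ is a $C$-bottleneck. This contradiction proves the claim.

Take the direct sum of the graphic matroids of these multigraphs and, for each root, the matroid of rank one on its links. Join two links if their squares share an edge, unless they are links of the same root. Condition (i) of Lemma \ref{base} follows from the claim and (P1). A root lies only in the squares of its own links, so (P3) gives condition (ii). We obtain links with edge-disjoint squares which connect the rich cycles of each color and attach every cycle with a root to a rich cycle.

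\medskip\noindent\emph{Switching.}
Process the selected links in the following order: ordinary links of ring type, root links of ring type, and links of bead type. Switch the square of a link of color $c$ if its two edges of color $c$ lie on different cycles at that moment.

Each such switch also merges two cycles of the other color involved. For the bead type this holds because a bead occurs in at most one selected link, so both beads are still intact. For the ring type it suffices to check that the ring is still intact. Apart from its handle, only its root can occur in a link, and that link is not processed in the first phase. In the second phase $c$ is exceptional, so the color of the ring is not. Hence the root link of the ring is of bead type and comes later.

Thus cycles only merge, and in the end all $c$-cycles other than beads lie in one cycle. Links use only natural edges and handles, so all latches and painted paths are intact. Finally, go through the beads, and switch the latch of each one which is not yet on the main cycle of its color. This splits no cycle, and every color becomes a Hamilton cycle. \hfill$\Box$

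\section{Decomposing Cayley graphs with bottlenecks}\label{sec:bottle}

In this section we complete the proof of Theorem \ref{main}. Suppose first that $G$ has no $3C$-bottleneck. If $d$ is even, Proposition \ref{robust} applies. If $d$ is odd, delete an involution $g$ from $S$. If the remaining graph is connected, the proposition applies again.

Otherwise $G$ consists of two copies of a connected Cayley graph of even degree and of order more than $3Cd$, joined by the matching of direction $g$. Decompose both copies in the same way, using the even case of the theorem, whose proof is completed below. Greedily choose disjoint edges in one copy, one from each Hamilton cycle, and switch the squares which they form with their translates by $g$. This gives the required decomposition.

\medskip
Now suppose that $G$ has a $3C$-bottleneck. Pass to this subgroup and the generators inside it, and repeat as long as possible. Each step at least halves the order, so after $O(1)$ steps we reach a subgroup $H$ with
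\[N:=|H|\le3Cd,\qquad |S\setminus H|=O(1),\]
such that $\Cay(H,S\cap H)$ has no $3C$-bottleneck. In particular, $S\cap H$ still generates $H$ after any $3C$ of its elements are deleted. In this section the constants in $O(\cdot)$ may depend on $C$ and $R$, and $1/d\ll\rho\ll q\ll\xi$.

If $|S\cap H|$ is odd, remove an involution $h_0$ from it. Let $X$ be the Cayley graph on $H$ of the remaining $2r=d-O(1)$ generators. It is connected and has no $C$-bottleneck. Fix its colors, which we call \emph{inner}, and its teams. Edges with these directions are also called inner.

Pair the other generators into \emph{outer} colors. If $d$ is odd, one involution forms an outer color by itself, and its class only has to stay a perfect matching. When possible we choose $h_0$ for this role and delete its edges. If $h_0$ does not exist or has been deleted, put $h_0=0$. Two vertices are \emph{close} if they differ by $0$ or $h_0$.

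From now on a coset is a coset of $H$. For a coset $Y$ and $g\in S\setminus H$, the $N$ edges $(x,g)$ with $x\in Y$ form a \emph{bundle}. The cosets and bundles form a connected multigraph $\overline G$ of bounded degree. A \emph{port} is a square made of two edges of a bundle and two inner edges. Switching it gives an inner color two edges between cosets, and gives an outer color an edge in each of the two cosets. We identify the edges of a bundle with the vertices of $X$, which we call \emph{positions}. Its ports then become edges of $X$.

We will switch an almost perfect matching of ports in each bundle. Let $D$ be the set of inner edges of all squares selected so far. An inner edge is \emph{blocked} if it meets an edge of $D$ of the same natural color. New edges will always be chosen so that condition (i) of Proposition \ref{robust} holds in every coset. Fix an inner generator $h$. Call a direction \emph{banned} if it belongs to the color of $h$ or to $\{0,\pm h\}+\{0,h_0\}$, and let $A$ be the set of unbanned inner generators. Then $A$ generates $H$.

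\medskip\noindent\emph{Step 1: Crossing squares.}
Consider every coset $Y$ and every two generators $g,g'\notin H$ of different colors with $g'\not\equiv\pm g\pmod H$. Choose a square $x,x+g,x+g+g',x+g'$ with $x\in Y$. Its vertices lie in four different cosets. Each coset meets $O(1)$ such squares, so we can choose them greedily with no close vertices in different squares. Switch all of them.

\medskip\noindent\emph{Step 2: Marked ports.}
Nominate each port of direction $h$ independently with probability $q$. \emph{Mark} a nominated port if none of its vertices is close to a vertex of a crossing square or of another nominated port. All marked ports will be switched, and their inner edges are called marked as well.

For a coset $Y$ and an outer color $c$, let $Z\subseteq Y$ consist of the $x$ for which $(x,h)$ is a marked edge that receives color $c$. Consider up to three ports of direction $h$ in one bundle, away from the crossing squares. If no two of them differ by an element of $\{0,\pm h\}+\{0,h_0\}$, they are all marked with probability at least $(q/2)^3$. Put $\kappa'=q^4$. By Lemma \ref{conc} we may assume the following.
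\begin{itemize}
\item For all $Y$ and $c$, the graph on $Z$ of all edges with direction in $A$ satisfies (i) and (ii) of Lemma \ref{cuts} in $Y$, with $2\kappa'$ in place of $\kappa$, and all elements of $A$ are common.
\item In each bundle, the set $W$ of positions not used by marked ports or crossing squares has size $(1-O(q))N$, and every position has $2r|W|/N+o(d)$ neighbors in $W$.
\end{itemize}

Until Step 5, the part of $D$ in a coset will consist of the marked edges, $O(1)$ sets satisfying (ii) and (iii) of Proposition \ref{robust} with $O(\rho)$ in place of $\xi$, and $O(\rho d)$ further edges. Consequently:
\begin{equation}\label{blocked}
\text{\parbox{0.8\textwidth}{$O(\rho d)$ edges are blocked at each vertex, and $O(\rho d)$ edges of each unbanned direction are blocked in each coset.}}
\end{equation}

\medskip\noindent\emph{Step 3: Matchings of ports.}
We treat the bundles one at a time, extending the marked ports of each to a matching. Bundle edges outside this matching and outside the crossing squares are \emph{uncovered}. There will be between $1$ and $O(\rho d)$ of them in each bundle. No end of an uncovered edge will be close to an end of another one, or to a vertex of a crossing square.

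Consider a bundle of color $c$. Put each position of $W$ in a reserve $W_0$ with probability $\rho$, and let $W_1=W\setminus W_0$. In each of the two cosets joined by the bundle, consider the edges inside the coset which are already destined for color $c$. They form paths and cycles, and each position of $W_1$ is an end of a path, possibly a trivial one. Let $\sigma=\lceil1/\rho\rceil$. Give every path a random orientation and a random label in $\mathbb Z_\sigma$. A trivial path is declared at random to be an initial or a terminal end.

A port within $W_1$ is \emph{allowed} if, in both cosets, it joins the terminal end of a path with some label $i$ to the initial end of a path with label $i+1$. Any cycle closed by allowed ports contains at least $\sigma$ paths. So a matching of allowed ports closes at most $\rho N$ cycles in each coset.

Retain every port independently with probability $\rho$. With high probability the retained ports satisfy (ii) and (iii) of Proposition \ref{robust} with $O(\rho)$ in place of $\xi$. Form a hypergraph whose vertices are the positions in $W_1$ and the inner colors. A retained allowed port $xy$ of natural color $c'$ gives the edge $\{x,y,c'\}$ with probability $2r/N$, and the edge $\{x,y\}$ otherwise. Put
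\[\Delta=\frac{\rho}{4\sigma^2}\cdot\frac{2r|W_1|}N.\]
We use the concentration bound from the proof of Lemma \ref{conc}, conditioning on the choices at a position when counting its neighbors. With high probability, every position has degree $(1+o(1))\Delta$, every color has degree at most $(1+o(1))\Delta$, and a fraction $2r/N+o(1)$ of the edges are triples. The codegrees are at most $2$.

Delete the $O(d)$ ports which are banned or have a blocked edge, and apply Theorem \ref{kahn} with $\eta=\rho^2$. On average, a matching in the resulting partition misses $O(\rho^2d)$ positions of $W_1$ and $O(qd)$ colors. By Markov's inequality some matching satisfies both bounds, and we select its ports.

Call $x\in W_0$ \emph{unsafe} if its bundle edge has an end close to a crossing square or to an earlier uncovered edge, or if $h_0\ne0$ and $x+h_0\in W_0$. With high probability there are $O(\rho^2d)$ unsafe positions. Also, by \eqref{blocked}, with high probability every position is joined to at least $\rho d/5$ safe positions of $W_0$ by unbanned, unblocked ports. Greedily match the unsafe positions and the missed positions of $W_1$ to safe ones. The uncovered edges now have the required properties, and the matching has $(1-O(\rho))N/2$ ports.

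We also need enough ports to connect the inner colors. If all generators outside $H$ have the same color, we declare every inner color \emph{required} on every bundle. Suppose that the matching has fewer than $r$ ports. Then $N\le(1+O(\rho))2r$, so $X$ is almost complete. For two uncovered positions $x,y$, there is therefore an unmarked port $x'y'$ of the matching such that $xx'$ and $yy'$ are unbanned and unblocked. Replace it by these two ports. After $O(\rho d)$ replacements we have $r$ ports. As $N>2r$, an uncovered edge remains.

If the generators outside $H$ have at least two colors, every bundle can be bypassed in $\overline G$ by a path of length at most three, using a generator of another color. Partition the bundles into $O(1)$ groups so that bundles in one group are at distance more than three. Distribute the inner colors evenly among the groups, and declare each color required on all bundles outside its group. A bundle then requires at most $(1-\gamma)r$ colors for some $\gamma\gg q$.

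In both cases each bundle has at least as many ports as required colors, and the bundles requiring a given inner color form a connected spanning subgraph of $\overline G$. Switch all the selected ports.

\medskip\noindent\emph{Step 4: The outer colors.}
Let $c$ be an outer color other than the perfect matching. By the uncovered edges and the crossing squares, $c$ has an edge between any two cosets which are adjacent in $\overline G$. We use the following observation.
\begin{quote}
$(**)$ A recoloring inside a coset $Y$ which places all of $Y$ on one $c$-cycle does not separate vertices which were on a common $c$-cycle.
\end{quote}
It therefore suffices to achieve this for each coset $Y$ in turn.

Initially $O(\rho d)$ cycles of color $c$ meet $Y$. Indeed, $O(\rho d)$ edges of this color leave $Y$, the marked edges and the edges of direction $h_0$ form no cycle, and Step 3 closed $O(\rho d)$ cycles. We will make $O(\rho d)$ switches. Let $Z$ refer to the marked edges in $Y$ which currently have color $c$. Let $\Lambda$ consist of the edges $(x,b)$ in $Z$ with $b\in A$ such that $(x,b)$ and $(x+h,b)$ are unblocked. By \eqref{blocked}, the first property of Step 2 holds throughout for $\Lambda$, with $\kappa'$ in place of $2\kappa'$. Also, every point of $Z$ has at least $\kappa'd$ neighbors in $\Lambda$.

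Suppose that $Z$ meets more than one cycle. Then some edge of $\Lambda$ joins two different cycles. For otherwise, apply Lemma \ref{cuts} to the indicator $\varphi$ of one cycle. No edge is cut, so $\psi$ is constant, and part (a) shows that $\varphi$ is constant too. Switching the corresponding square merges the two cycles. Call this operation I.

Call a $c$-cycle meeting $Y$ \emph{bare} if it misses $Z$. A bare cycle has an edge $(x,b)$ in $Y$ with $b\in A$. Initially this follows from the separation of the uncovered edges and crossing squares, and later from the fact that all new edges have directions in $A$. At least $\kappa'd/2$ elements $a\in A$ satisfy all of the following:
\begin{itemize}
\item $a$ is not in the color of $b$, and $(x+a,b)\in\Lambda$;
\item $(x,a)$ and $(x+b,a)$ are unblocked;
\item the marked edges $(x+a,h)$ and $(x+a+b,h)$ lie on cycles with at least three marked edges in $Y$.
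\end{itemize}
Operation II switches the square on these two marked edges, which gives $(x+a,b)$ color $c$, and then switches the square on $(x,b)$ and $(x+a,b)$. The first switch adds at most one cycle and the second removes one. The number of bare cycles drops, unless the two marked edges are \emph{consecutive}, that is, joined by a path of color $c$ with no marked edge in $Y$. In that case either it still drops, or our bare cycle is replaced by one containing this path.

Call a direction \emph{awkward} if at least $\kappa'd/20$ consecutive pairs differ by it. There are $O(1/\kappa')$ awkward directions. If $b$ is not awkward, some $a$ gives a pair which is not consecutive. If instead every $a$ gives a consecutive pair, we get at least $\kappa'd/8$ edge-disjoint paths. All but $O(\rho d)$ of them stay in $Y$, and each of those has an edge with direction in $A$. Only $O(\rho d/\kappa')$ edges of color $c$ in $Y$ have an awkward direction in $A$. So we can choose $a$ whose path has an edge with a direction in $A$ that is not awkward. If the number of bare cycles does not drop, a second operation II on this edge succeeds.

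Thus twice the number of cycles meeting $Y$, plus the number of bare cycles, decreases with every one or two operations. After $O(\rho d)$ operations, $Y$ lies on one cycle. Doing this for all $Y$ and $c$ makes these outer colors Hamilton cycles.

\medskip\noindent\emph{Step 5: Missing colors.}
In each bundle, $O(qd)$ required colors are not the natural color of any selected port. We correct this by recoloring the inner edges of some ports. These switches are selected now, from unblocked edges, but are performed before all those above. They do not affect the outer colors. During this step, $O(qd)$ edges are blocked at each vertex, and in each direction within a coset.

An inner edge $(x,b)$ of a port can be given an inner color $c\not\ni b$ whenever $(x,c^+)$ and $(x+b,c^+)$ are unblocked. Indeed, choose a generator $w$ and switch the squares with directions $c^+,w$ at $x$ and at $x+b$. Then $(x,w)$ and $(x+b,w)$ have color $c$, and we switch the square which they form with $(x,b)$. For all but $O(qd)$ choices of $w$, the nine additional edges are unblocked, and those of the same natural color are disjoint.

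While a required color $c$ is missing, some port $e$ is not needed to represent a required color. Among the ports not yet recolored, choose $(1-O(q))r$ with distinct colors. All but $O(qd)$ of these ports $e'$ are such that, in both cosets, $e'$ can be given color $c$ and $e$ can be given the color of $e'$. Make these two changes, which involve disjoint sets of edges for a suitable choice of $e'$ and of the generators $w$. In the end every required color has a port. Hence the edges of each inner color connect all the cosets.

\medskip\noindent\emph{Step 6: The inner colors.}
In each coset $Y$, the set $D$ satisfies (i)--(iii) of Proposition \ref{robust}, since $q\ll\xi$. All inner edges outside $D$ are natural. For an inner color $c$, each vertex of $Y$ covered by $D_c$ has exactly one edge of color $c$ which is not an inner edge outside $D$. This edge either lies in $D$ or starts a path through other cosets, and in both cases it leads to another vertex covered by $D_c$. This defines a matching $F_c$.

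Apply Proposition \ref{robust} to the copy of $X$ on $Y$. It recolors the inner edges of $Y$ outside $D$ so that, for every inner color, $Y$ lies on one cycle. Treat the cosets one at a time. By $(**)$ and Step 5, every inner color becomes a Hamilton cycle. This proves Theorem \ref{main}. \hfill$\Box$

\section{Concluding remarks}

The constant $d_0$ given by our proof is enormous, and we have not tried to estimate it. Every step relies on having many generators to choose from, so the remaining degrees in Conjecture \ref{conj} will need a different argument.

Commutativity is used mainly to ensure that any two edges at a vertex lie on a square. Such $4$-cycles also exist in a Cayley graph whose generating set is closed under conjugation, although their opposite edges need not come from the same generator. It would be interesting to know whether all connected graphs of this kind with large degree have Hamilton decompositions.

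It is also natural to ask how many Hamilton decompositions an abelian Cayley graph has. Permanent estimates are well suited to counting, but we apply them only inside subgroups of bounded order, and a sharp answer would require using them on the whole graph.

\end{document}
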